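# Nonparametric estimation of product distributions over all convex sets with nearly linear sample size

Claude

*Autonomous unpublished manuscript*

## Abstract

Uniform estimation of the probabilities of convex sets in $\mathbb R^d$ faces two obstacles: (i) the empirical measure converges at a rate whose exponent deteriorates with $d$, and (ii) the distribution-free guarantees available under independence of the coordinates require a sample size of order $d^2$, whereas the known lower bound is of order $d$. We show that the lower bound has the correct exponent. For every product distribution on $\mathbb R^d$, the product of the empirical marginals is accurate to within $\varepsilon$ on all convex sets once the sample size exceeds $d$ times a fixed polynomial in $\log d$ and $1/\varepsilon$. No density, moment or support condition is imposed. The result follows from a deterministic inequality that bounds the convex distance between two product distributions by a Hellinger-type discrepancy of their marginals on intervals. Its proof rests on two anti-concentration inequalities for convex sets under arbitrary discrete product distributions. As an application, the $m$ out of $n$ bootstrap with replacement is consistent, simultaneously for all quasi-convex statistics of real observations, for resample sizes up to $n/\mathrm{polylog}(n)$.

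## 1 Introduction

Many events of statistical interest state that a convex function of independent inputs stays below a threshold. The function may be the completion time of a project with independent task durations, the operator norm of a matrix with independent entries, or the largest of a collection of linear contrasts. When the event is chosen after the data have been seen, one needs an estimate of the joint distribution that is accurate on all convex sets at once. We ask how many observations such an estimate requires as the number $d$ of inputs grows.

The classical approach uses the empirical measure. Ranga Rao (1962) showed that it converges uniformly over convex sets under absolutely continuous distributions. The convergence is slow, however. For the uniform distribution on a cube, every set of $n$ points has discrepancy at least of order $n^{-2/(d+1)}$ (Schmidt, 1975). Without any restriction on the distribution, no estimator is uniformly accurate, since convex sets have infinite VC dimension for $d\ge2$.

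Independence of the coordinates changes the problem. Convex sets meet axis-parallel lines in intervals, so the marginals can be replaced by their empirical counterparts one at a time. The arguments of Cai and Daskalakis (2017) and Livni and Mansour (2019) then show that $O(d^2/\varepsilon^2)$ observations suffice; see also Harms and Yoshida (2022) for related discretizations. Holzman, Moran and Shlimovich (2026) developed this observation into a general theory of uniform estimation in product spaces, with convex sets as a leading example. They record the quadratic upper bound, give a lower bound linear in $d$, and leave open the correct dependence on $d$ and the structure of a class that governs it. Nearly linear bounds were known for marginals with supports of bounded size, and for problems with a monotonicity property (Guo, Huang and Zhang, 2019; Guo et al., 2021). Neither covers convex sets under general marginals.

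A separate literature controls the probability near the boundary of a convex set. Ball (1993) and Nazarov (2003) showed that the largest Gaussian surface area is of order $d^{1/4}$, which underlies the Berry–Esseen bound of Bentkus (2003). Black, Blais and Harms (2024) obtained a discrete analogue on $\{0,\pm1\}^d$ by counting the crossings of a random walk. These results depend on the particular marginals, and no such bound holds for all of them: every point of $\{0,1\}^d$ is extreme, so convexity imposes no restriction on that cube. An arbitrary marginal can behave like a Gaussian in some places and like a two-point law in others, on any number of scales.

Here we determine the exponent of $d$ for convex sets. At every fixed small accuracy, the distribution-free sample complexity is $d$ up to a polylogarithmic factor, and the product of the empirical marginals attains it. We partition each marginal into polylogarithmically many cells. Errors in the masses of the cells are controlled in Hellinger distance. Errors within the cells are shown to carry a point out of a convex set only with small probability. Our dependence on $1/\varepsilon$ is polynomial, and we do not claim that it is optimal.

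## 2 Convex distance between product distributions

Let $P=P_1\otimes\cdots\otimes P_d$ and $Q=Q_1\otimes\cdots\otimes Q_d$ be Borel probability measures on $\mathbb R^d$, and define
$$\Delta(P,Q)=\sup\{|P(K)-Q(K)|:K\subseteq\mathbb R^d\text{ Borel and convex}\}.$$
We write $e_1,\dots,e_d$ for the coordinate vectors and $C$ for an absolute constant whose value may change. For measures on a finite set, let $H^2(p,q)=\sum_s\{\sqrt{p(s)}-\sqrt{q(s)}\}^2$. For probability measures, the total variation distance is at most $H$, and $H^2$ is subadditive over products.

### 2.1 Closeness on Intervals

Replacing one marginal at a time and applying Fubini's theorem gives
$$\Delta(P,Q)\le\sum_{i=1}^d\sup_I|P_i(I)-Q_i(I)|,\tag{1}$$
where $I$ ranges over intervals. For empirical marginals each term is of order $n^{-1/2}$, which is the source of the quadratic bound. We measure closeness on a square-root scale instead.

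**Assumption A1 (Interval closeness).** For some $\delta\in(0,1/2]$, every $i$ and every interval $I$,
$$\big\{\sqrt{P_i(I)}-\sqrt{Q_i(I)}\big\}^2\le\delta.$$

Throughout, $\lambda=\lceil\log_2(1/\delta)\rceil$. Assumption A1 allows $P_i$ and $Q_i$ to be mutually singular. In particular, it holds between any distribution and its empirical version with $\delta$ of order $(\log n)/n$.

### 2.2 Tensorization

Under Assumption A1, inequality (1) gives $\Delta(P,Q)\le2d\sqrt\delta$, which is informative only when $d^2\delta$ is small. Our main result replaces $d^2\delta$ by $d\delta$. All proofs are given in the Supplementary Materials.

**Theorem 1 (Tensorization of the convex distance).** *There is an absolute constant $c\in(0,1]$ such that, under Assumption A1,*
$$\Delta(P,Q)\le2\lambda\,(d\delta)^c.$$

The quantity $d\delta$ is the right one. For small $\delta$, Bernoulli marginals with means $1/2$ and $1/2+\sqrt\delta$ satisfy Assumption A1, and the half-space $\{\sum_ix_i\le d/2\}$ separates their products by a constant when $d\delta$ is of order one.

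## 3 Depth theory for convex sets under product distributions

To prove Theorem 1, we couple $Y\sim Q$ with a vector $X$ whose law is close to $P$ in total variation. We then show that, for each convex $K$, the event $\{X\in K,\ Y\notin K\}$ is unlikely. The two vectors may differ in every coordinate, so we need to know that a typical point of $K$ lies at some depth inside it.

In the next two lemmas, $K\subset\mathbb R^d$ is bounded, open and convex. The variables $U_1,\dots,U_d$ are independent and take values in finite sets of *states*. Each state $s$ has a real *location* $x(s)$, and $X=x(U)=(x(U_1),\dots,x(U_d))$.

A *block* $B$ is a set of states of one coordinate with positive probability, and $\operatorname{diam}B=\max x(B)-\min x(B)$. A family of blocks $B_1<B_2<\cdots$ is *ordered* if its members are disjoint and $\max x(B_j)\le\min x(B_{j+1})$ for all $j$.

**Lemma 1 (Depth along the axes).** *Let $\lambda\ge4$, $m\ge1$ and $\Lambda\ge10\lambda$ be integers, with $d\le2^\lambda$. For each $i$, let $\mathcal B_i$ be an ordered, possibly empty, family of blocks whose probabilities are within a factor of four of one another. Give each block a reach $\eta_B\in[\operatorname{diam}B,\,2\operatorname{diam}B]$. Suppose that, for each $i$, no real number lies in more than $2m$ of the intervals*
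$$\big(\min x(B),\ \max x(B)+\eta_B\big],\qquad B\in\mathcal B_i.\tag{2}$$
*Call $B\in\mathcal B_i$ anchored if it starts a chain $B=B_1<\cdots<B_{\Lambda m}$ in $\mathcal B_i$ with nondecreasing reaches. Then*
$$\Pr\{X\in K,\text{ and some }U_i\text{ lies in an anchored block }B\text{ with }X+\eta_Be_i\notin K\}\le\frac{64\lambda^3}{\Lambda}.$$
*The mirror image, with chains and displacements directed to the left, also holds.*

A union bound over coordinates would cost a factor of $d$, whereas Lemma 1 costs only a power of $\lambda$. Its proof charges points near the boundary to points outside $K$, and uses convexity to limit the charge that each receives. A similar charging principle appears, for union-closed families, in Karpas (2017).

Depth along the axes protects against displacements of small $\ell_1$ norm. The next lemma handles the drift and variance of random displacements spread over many coordinates. It adapts the crossing idea of Black, Blais and Harms (2024). Here the walk redraws a few coordinates from neighboring blocks, on the side for which its drift points away from $K$.

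**Lemma 2 (Depth against drift and noise).** *For each $i$ in a subset of the coordinates, let $B_i^-<B_i<B_i^+$ be blocks with $\Pr(U_i\in B_i)\le4\Pr(U_i\in B_i^\pm)$, and let $\eta_i>0$. Suppose there are $R^-,R^+\ge1$, not depending on $i$, such that every distance between a location in $B_i$ and a location in $B_i^\pm$ lies in $[R^\pm\eta_i,4R^\pm\eta_i]$.*

*Let $b_i=b_i(U_i)\ge0$ vanish outside $B_i$, with $\sum_i\mathsf Eb_i^2\le\tau^2$ for some $\tau>0$. For $\theta\in(0,1]$, let $E$ be the event that $X\in K$ and some $w\in\mathbb R^d$ satisfies all of the following:*

1. *$\langle w,y-X\rangle<1$ for all $y\in K$;*
2. *$|w_i|\eta_i\le1$ whenever $U_i\in B_i$;*
3. *$|\sum_iw_i\eta_ib_i|>\theta$ or $\sum_iw_i^2\eta_i^2b_i>\theta^2$.*

*Then $\Pr(E)\le C(\tau/\theta^2)^{1/6}$.*

We next describe the displacements to which these bounds are applied. Let $B$ be a finite ordered set of *sites* with nondecreasing locations $x(s)$. A *run* is a set of consecutive sites. Let $p$ and $q$ be strictly positive measures on $B$, of mass at most one, such that
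$$\big\{\sqrt{p(I)}-\sqrt{q(I)}\big\}^2\le\delta\quad\text{for every run }I.\tag{3}$$

**Lemma 3 (Couplings within a cell).** *In each of the following cases, there is a strictly positive measure $p'$ of mass $q(B)$ with $H^2(p',p)\le13\lambda\delta$, and a coupling of $S'\sim p'/q(B)$ and $S\sim q/q(B)$, with the stated property.*

*(a) $x(S')\le x(S)$ almost surely. Alternatively, the reverse inequality may be prescribed.*

*(b) Given $\eta>0$ with $\operatorname{diam}B\le\eta$, the function $a(s)=\eta^{-1}\mathsf E\{|x(S)-x(S')|\mid S=s\}$ satisfies $\sum_sq(s)a(s)^2\le400\delta$.*

Part (a) follows the idea of Guo, Huang and Zhang (2019) of comparing an empirical distribution with a stochastically ordered perturbation of the truth. Part (b) bounds a weak transport cost of the type introduced by Marton (1996), using a dyadic coupling of the kind employed by Fournier and Guillin (2015).

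The last lemma shows that anchored blocks are plentiful whatever the spacing of the marginals. For distinct numbers $\ell_1,\dots,\ell_N$, let $\mathcal R_m$ be the set of indices $j$ for which $\ell_{j'}>\ell_j$ for some $j<j'\le j+m$. Call $j$ *right-anchored at scale $m$* if there are indices $j=j_1<\cdots<j_{\Lambda m}$ in $\mathcal R_m$ along which $\ell$ increases. Define $\mathcal L_m$ and *left-anchored* by reversing the order of the indices.

**Lemma 4 (Abundance of anchors).** *Let $\Lambda\ge1$ be an integer, $k=2^{16}\Lambda^4$ and $N\le2k$. All but at most $k$ indices are right- or left-anchored at some scale $m\in\{8,128\Lambda\}$.*

## 4 Uniform estimation and statistical inference

Suppose that $n$ independent observations from $P_i$ are available for each $i$, as is the case when we observe $n$ independent vectors from $P$. Let $\hat P_i$ be their empirical distribution, and let $\hat P=\hat P_1\otimes\cdots\otimes\hat P_d$. A draw from $\hat P$ is obtained by resampling each coordinate separately. The samples for different coordinates may be dependent, and may even coincide.

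**Theorem 2 (Uniform convergence over convex sets).** *For every product distribution $P$ on $\mathbb R^d$ and every $\gamma\in(0,1/2]$, with probability at least $1-\gamma$,*
$$\Delta(\hat P,P)\le C\log(2n)\left\{\frac{d\log(2nd/\gamma)}{n}\right\}^c.\tag{4}$$
*In particular, for $\varepsilon\in(0,1]$, we have $\Delta(\hat P,P)\le\varepsilon$ with probability at least $1-\gamma$ whenever*
$$n\ge d\,\{C\log(2d/\gamma)/\varepsilon\}^{C}.$$

Inequality (4) gives simultaneous confidence intervals for the probabilities of all convex sets, including sets selected from the data.

The exponent of $d$ cannot be improved by any estimator. Every subset of $\{0,1\}^d$ is the intersection of its convex hull with the cube. For Bernoulli marginals, the problem is therefore estimation in total variation, which requires $\Omega(d)$ observations for sufficiently small fixed $\varepsilon$ and $\gamma$ (Holzman, Moran and Shlimovich, 2026, Example 5). The minimax sample complexity at any such accuracy thus lies between a constant multiple of $d$ and $d\,\mathrm{polylog}(d)$.

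## 5 Application to the $m$ out of $n$ bootstrap

Let $W_1,\dots,W_n$ be independent draws from a distribution $F$ on $\mathbb R$. Let $W_1^*,\dots,W_m^*$, with $m\le n$, be drawn from them with replacement. Subsampling without replacement is valid under very weak conditions when $m/n\to0$ (Politis and Romano, 1994). With replacement, the general theory requires either $m^2/n\to0$ or a condition that the statistic be insensitive to ties (Bickel, Götze and van Zwet, 1997). Some restriction is necessary: for continuous $F$, the indicator of a tie distinguishes the resample from a fresh sample once $m^2/n\to\infty$.

Convexity alone suffices for almost the whole range of $m$. Recall that $T:\mathbb R^m\to\mathbb R$ is *quasi-convex* if its sublevel sets are convex.

**Theorem 3 (Bootstrap consistency for quasi-convex statistics).** *For every $F$ and every $\gamma\in(0,1/2]$, with probability at least $1-\gamma$,*
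$$\sup_T\sup_{t\in\mathbb R}\big|{\Pr}^*\{T(W_1^*,\dots,W_m^*)\le t\}-\Pr\{T(W_1,\dots,W_m)\le t\}\big|\le C\log(2n)\left\{\frac{m\log(2n/\gamma)}{n}\right\}^c,$$
*where $T$ ranges over all Borel quasi-convex functions and ${\Pr}^*$ is conditional on the data. There is an absolute constant $C_1$ such that the left side tends to zero almost surely whenever $m\le n/(\log n)^{C_1}$.*

The statistic need not be symmetric or smooth, and it need not have a limit law. The range of $m$ is optimal up to the logarithmic factor. Indeed, if $m$ is proportional to $n$ and $F$ is Bernoulli$(1/2)$, the resampled law of the sum is displaced by an amount comparable to its standard deviation. Theorem 3 concerns the law of $T$ at sample size $m$. Extrapolation to sample size $n$ requires the usual information on scaling.

## 6 Discussion

We have shown that the sample size needed to estimate a product distribution over all convex sets is nearly linear in the dimension, and that an estimator with no tuning parameters attains it. Up to logarithms, arbitrary real marginals are therefore no harder than Bernoulli marginals at fixed accuracy. The earlier quadratic bound uses only the sections of a set along the axes. Our argument uses supporting hyperplanes, which tie the sections in different directions together.

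Two quantitative questions remain. First, the constant $c$ produced by our proof is small, and we have not tried to optimize it. The bound $O(d^2/\varepsilon^2)$ remains better when $\varepsilon$ is below a small negative power of $d$, and we have not determined whether $d\,\mathrm{polylog}(d)/\varepsilon^2$ observations always suffice. Second, we have not determined the exact power of $\log d$.

## Supplementary Materials

### S1 Proof of Lemma 1

**Layers and targets.** Let $\iota(B)$ be the greatest length of a chain with nondecreasing reaches that starts at $B$. Put $L=\lfloor\Lambda m/(2\lambda)\rfloor$, so that $L\ge\Lambda m/(4\lambda)$ and $\lambda(L+3)<\Lambda m$. For $0\le t\le\lambda$, let *layer $t$* consist of the blocks with $\iota(B)\ge\Lambda m-t(L+3)$. The layers increase with $t$, and layer $0$ consists of the anchored blocks.

Let $B$ be in layer $t<\lambda$, with $\eta_B>0$. Fix a longest chain $B=B_1<B_2<\cdots$, which has at least $L+4$ terms, and set $T(B)=B_5\cup\cdots\cup B_{L+4}$. This set has three properties.

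- Its blocks belong to layer $t+1$ and have reach at least $\eta_B$.
- Its locations exceed $\max x(B)+\eta_B$, because $B_2,B_3,B_4$ each have diameter at least $\eta_B/2$.
- It satisfies $\mu_i(T(B))\ge L\mu_i(B)/4$, where $\mu_i$ is the law of $U_i$.

Write $\mu=\bigotimes_i\mu_i$. Call coordinate $i$ *exposed* at a state vector $u$ if $x(u)\in K$, $u_i$ lies in some $B\in\mathcal B_i$, and $x(u)+\eta_Be_i\notin K$. This forces $\eta_B>0$. Let $N_t(u)$ be the number of exposed coordinates whose block is in layer $t$. We must bound $\Pr\{N_0(U)\ge1\}$.

If $N_0(u)\ge1$, then $N_{t+1}(u)\le2N_t(u)$ for some $t<\lambda$, since otherwise $N_\lambda(u)>2^\lambda\ge d$. Hence, with $0/0=0$,
$$\Pr\{N_0(U)\ge1\}\le2\sum_{t=0}^{\lambda-1}\mathsf E\,\frac{N_t(U)}{N_{t+1}(U)}.\tag{5}$$

**Charging.** Fix $t$. For a state vector $z$, let $z^{i,s}$ denote $z$ with its $i$th entry replaced by $s$. Call $(i,s)$ *admissible for $z$* if $s$ lies in a block $B(s)$ of layer $t$, coordinate $i$ is exposed at $z^{i,s}$, and $z_i\in T(B(s))$. Redrawing the exposed coordinate from its target gives the identity
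$$\mathsf E\,\frac{N_t(U)}{N_{t+1}(U)}=\sum_z\mu(z)\sum_{(i,s)\text{ admissible}}\frac{\mu_i(s)}{\mu_i(T(B(s)))}\cdot\frac1{N_{t+1}(z^{i,s})}.\tag{6}$$

Fix $z$, and let $i$ occur in an admissible pair. The line through $x(z)$ in direction $e_i$ meets $K$ in a nonempty open interval. Let $r_i$ be the $i$th coordinate of its right endpoint, which depends only on $z$ and $i$. Every admissible $(i,s)$ satisfies
$$x(s)<r_i\le x(s)+\eta_{B(s)}<x(z_i).\tag{7}$$
By the hypothesis on the intervals (2), at most $2m$ blocks $B(s)$ occur for this $i$. Therefore
$$\sum_{s:\,(i,s)\text{ admissible}}\frac{\mu_i(s)}{\mu_i(T(B(s)))}\le\frac{8m}L\le\frac{32\lambda}\Lambda.\tag{8}$$

**Use of convexity.** Put $g_i=x(z_i)-r_i>0$. Suppose that $(i,s)$ and $(j,s')$ are admissible, $j\ne i$, and
$$g_j/\eta_{B(s')}\le g_i/\eta_{B(s)}.\tag{9}$$
We claim that $j$ is counted by $N_{t+1}(u)$, where $u=z^{i,s}$.

Take a supporting hyperplane at the boundary point $x(z)-g_ie_i$. Thus $\langle w,y\rangle<h$ on $K$, where $h=\langle w,x(z)\rangle-w_ig_i$. Since $x(u)\in K$, (7) gives $w_i>0$. The point $x(z)-g_je_j$ lies in the closure of $K$, so $w_jg_j\ge w_ig_i>0$. Together with (9) and (7), this yields
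$$w_j\eta_{B(s')}\ge w_i\eta_{B(s)}\ge w_i\{r_i-x(s)\}=h-\langle w,x(u)\rangle.$$
The state $u_j=z_j$ lies in $T(B(s'))$, so its block is in layer $t+1$ and has reach at least $\eta_{B(s')}$. Moving $x(u)$ by that reach in direction $e_j$ therefore leaves $K$. This proves the claim.

Now order the coordinates that occur in admissible pairs by increasing value of $\min_sg_i/\eta_{B(s)}$, the minimum being over admissible $(i,s)$. If $i$ has rank $v$, the claim gives $N_{t+1}(z^{i,s})\ge v$ for every admissible $(i,s)$, counting $i$ itself. By (8), the inner sum in (6) is at most
$$\frac{32\lambda}{\Lambda}\sum_{v=1}^d\frac1v\le\frac{32\lambda(1+\log d)}\Lambda\le\frac{32\lambda^2}\Lambda.$$
Substitution in (5) proves the bound. The mirror image follows by negating all locations and replacing $K$ by $-K$. ∎

### S2 Proof of Lemma 2

Write $E=E^+\cup E^-$, according to whether a witness $w$ can be chosen with $\sum_iw_i\eta_ib_i\ge0$ or $\le0$. We treat $E^+$ using the blocks $B_i^+$ and $R=R^+$. The argument for $E^-$ is its mirror image.

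Put $M=8\cdot36^2/\theta^2$ and $L=\lfloor(M\tau)^{-1/2}\rfloor$. We may assume $M\tau\le1$, since otherwise the bound is trivial.

**A nearly stationary chain.** For $s\in B_i$, let
$$\ell_i(s)=\mathsf E(X_i\mid U_i\in B_i^+)-x(s)\in[R\eta_i,4R\eta_i].$$
Start a Markov chain at $U(0)=U$. At each step, independently over coordinates, a coordinate in state $s\in B_i$ is redrawn with probability
$$\pi_i(s)=\min\{1,\ Mb_i(s)R\eta_i/\ell_i(s)\}$$
from the law of $U_i$ conditioned on $B_i^+$. All other states stay fixed.

By any time $t\le L$, a state $s\in B_i$ has lost a fraction $f(s)\le LMb_i(s)$ of its mass, and the lost mass has been added proportionally to $B_i^+$. Set $f=0$ outside $B_i$. The squared Hellinger distance between the laws of $U_i(t)$ and $U_i$ is at most
$$\mathsf Ef^2+\frac{(\mathsf Ef)^2}{\Pr(U_i\in B_i^+)}\le5\,\mathsf Ef^2\le5L^2M^2\,\mathsf Eb_i^2,$$
by the Cauchy–Schwarz inequality. The laws of $U(t)$ and $U$ therefore differ by at most $3LM\tau$ in total variation.

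**One step.** Let $c_0=216^{-4/3}$. Call a state vector $u$ *critical* if $u\in E^+$ and
$$L^2M^2\sum_ib_i(u_i)^2\le\tfrac12c_0L^{-2/3}.\tag{10}$$
Fix a critical $u$ and a witness $w$. By (10), $Mb_i\le1/2$, so $Mb_i/4\le\pi_i\le Mb_i$.

Let $\xi$ be the inner product of $w$ with the displacement in one step from $u$. By condition 2, it is a sum of independent terms bounded by $4R$ in absolute value. Its mean $\nu$ and variance $\sigma^2$ satisfy
$$\nu=MR\sum_iw_i\eta_ib_i\ge0,\qquad\sigma^2\ge\sum_i\pi_i(1-\pi_i)w_i^2\ell_i^2\ge\frac{MR^2}8\sum_iw_i^2\eta_i^2b_i.$$
By condition 3, $\kappa:=\|\xi\|_2\ge36R\ge36$.

Independence gives $\mathsf E(\xi-\nu)^4\le3\sigma^4+64R^2\sigma^2\le4\kappa^4$, and so $\|\xi\|_4\le3\kappa$. Hölder's inequality then gives $\mathsf E|\xi|\ge\kappa^3/\|\xi\|_4^2\ge\kappa/9$. Since $\nu\ge0$,
$$\mathsf E(\xi-1)_+\ge\kappa/18-1\ge\kappa/36.$$

**Remaining outside $K$.** Let $\xi_1,\dots,\xi_L$ be independent copies of $\xi$, and consider the martingale
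$$V_t=\xi_1-1+\sum_{j=2}^t(\xi_j-\nu),\qquad1\le t\le L.$$
Let $G$ be the event that $V_1,\dots,V_L$ are all positive. We have
$$\|V_L\|_4\le3\kappa+1+(3L^2+4L)^{1/4}\kappa\le6\kappa\sqrt L.$$
On $\{V_1>0\}$, stop the martingale at its first nonpositive value. This gives
$$\kappa/36\le\mathsf E(V_1)_+\le\mathsf E(V_L1_G)\le6\kappa\sqrt L\,\Pr(G)^{3/4}.$$
Hence $\Pr(G)\ge c_0L^{-2/3}$. On $G$, every partial sum $\xi_1+\cdots+\xi_t$ exceeds one.

Realize the $\xi_j$ by marking each coordinate, at each of $L$ steps, with probability $\pi_i(u_i)$ and with an independent destination. The chain started at $u$ is obtained by acting only on the first mark of each coordinate. By (10), some coordinate is marked twice with probability at most $\sum_i(L\pi_i)^2\le\frac12c_0L^{-2/3}$. If none is, then
$$\langle w,x(U(t))-x(u)\rangle=\xi_1+\cdots+\xi_t\quad\text{for all }t\le L.$$
By condition 1, the chain started at a critical state therefore stays outside $K$ at times $1,\dots,L$ with probability at least $\frac12c_0L^{-2/3}$.

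**Last visit.** Return to the chain started at $U$. For $0\le t\le L$, consider the event that $U(t)$ is critical and that the chain is outside $K$ at all times in $(t,L]$. These events are disjoint, because critical states are located in $K$. By the Markov property,
$$\sum_{t=0}^L\Pr\{U(t)\text{ is critical}\}\le2L^{2/3}/c_0.$$
Combining this with near stationarity, and applying Markov's inequality to the failure of (10), we obtain
$$\Pr(E^+)\le\frac{2}{c_0L^{1/3}}+3LM\tau+\frac{2L^3M^2\tau^2}{c_0}\le C(M\tau)^{1/6}.\qquad∎$$

### S3 Proof of Lemma 3

**(a)** Plot the points $(p(I),q(I))$ as $I$ ranges over the initial segments of $B$, including the empty one. Let $p'(I)$ be the value of their least concave majorant at $p(I)$. Then $p'(B)=q(B)$, and $p'(I)\ge q(I)$ for every initial segment. The quantile coupling therefore has $x(S')\le x(S)$.

The ratio $\rho=p'/p$ is positive and nonincreasing along $B$, and $p'$ and $q$ give equal mass to each level set of $\rho$. Consequently, any set $G$ defined by restricting $\rho$ to an interval is a run, and $q(G)/p(G)$ is an average of $\rho$ over $G$.

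Suppose that $\sqrt\rho-1$ has constant sign on such a set $G$, with absolute value in $(t,2t]$. By (3),
$$\sum_Gp(\sqrt\rho-1)^2\le4t^2p(G)\le4\big\{\sqrt{q(G)}-\sqrt{p(G)}\big\}^2\le4\delta.$$
Apply this for both signs and for $t=2^{-1},\dots,2^{-\lambda}$. The sites with $|\sqrt\rho-1|\le2^{-\lambda}$ contribute at most $\delta$. The set $G=\{\sqrt\rho>2\}$ contributes at most $q(G)\le4\{\sqrt{q(G)}-\sqrt{p(G)}\}^2\le4\delta$. In total, $H^2(p',p)\le(8\lambda+5)\delta\le13\lambda\delta$. Reversing the order of the sites gives the opposite inequality.

**(b)** Take $p'=p\,q(B)/p(B)$, so that $H^2(p',p)\le\delta$ by (3). Enclose the locations in an interval of length $\eta$, and bisect repeatedly until each piece contains at most one location. Identify each piece with the run of sites located in it. For a nonempty piece $I$ with parent $I^\circ$, put
$$\rho_I=\frac{p(I)/p(I^\circ)}{q(I)/q(I^\circ)}.$$

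Draw $S$ from $q/q(B)$, and let $I_j(S)$ be its piece at depth $j$. Construct $S'$ by descending through the depths. Suppose $S'$ has been placed in $I_{j-1}(S)$. With probability $\min\{1,\rho_{I_j(S)}\}$, place it in $I_j(S)$. Otherwise, draw it from $p$ conditioned on the sibling of $I_j(S)$, and stop. If it reaches the last depth, draw it from $p$ conditioned on its final piece.

Conditionally on both variables having been placed in $I^\circ$, the law of $S$ is $q(\cdot\mid I^\circ)$, because the earlier decisions depend only on coarser pieces. The next step is thus a maximal coupling, and it sends $S'$ to each child $I$ with probability $p(I\mid I^\circ)$. By backward induction on the depth, $S'\sim p/p(B)$.

If the two variables first separate at depth $j$, their locations differ by at most $2^{1-j}\eta$. Therefore
$$a(s)\le\sum_{j\ge1}2^{1-j}(1-\rho_{I_j(s)})_+.$$
Using $(1-\rho)_+\le2|1-\sqrt\rho|$, and (3) for both $I$ and $I^\circ$, we have
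$$\sqrt{q(I)}\,(1-\rho_I)_+\le2\Big|\sqrt{q(I)}-\sqrt{p(I)}\Big|+2\sqrt{\frac{p(I)}{p(I^\circ)}}\,\Big|\sqrt{p(I^\circ)}-\sqrt{q(I^\circ)}\Big|\le4\sqrt\delta.$$
There are at most $2^j$ pieces at depth $j$. By Minkowski's inequality,
$$\|a\|_{L^2(q)}\le\sum_{j\ge1}2^{1-j}\,2^{j/2}\cdot4\sqrt\delta\le20\sqrt\delta.\qquad∎$$

### S4 Proof of Lemma 4

Put $m'=128\Lambda$. Every index belongs to at least one of the sets considered below, and we count the unanchored indices in each.

The indices outside $\mathcal R_8\cup\mathcal L_8$ are pairwise more than $8$ apart. There are at most $k/4+1$ of them.

Next, divide the indices into at most $N/m'+1$ windows of at most $m'$ consecutive indices. Within a window, $\ell$ increases along $\mathcal R_8\setminus\mathcal L_{m'}$, so all but the last $8\Lambda$ of these indices are right-anchored at scale $8$. This set therefore contains at most $8\Lambda(N/m'+1)\le k/8+8\Lambda$ unanchored indices. The same bound holds for $\mathcal L_8\setminus\mathcal R_{m'}$.

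Finally, the unanchored indices in $\mathcal R_{m'}\cap\mathcal L_{m'}$ carry no monotone subsequence of length $\Lambda m'$, since the index of its smallest term would be anchored. By the theorem of Erdős and Szekeres (1935), a sequence of more than $r^2$ distinct numbers has a monotone subsequence of length $r+1$. Hence there are at most $(\Lambda m')^2=k/4$ such indices.

The total is at most $3k/4+16\Lambda+1\le k$. ∎

### S5 Proof of Theorem 1

We show that there is an absolute constant $A\ge1$ such that, for $\varepsilon\in(0,1/2]$,
$$d\delta\le(\varepsilon/\lambda)^A\quad\Longrightarrow\quad P(K)\le Q(K)+\varepsilon\ \text{ for all Borel convex }K.\tag{11}$$
Assumption A1 is symmetric in $P$ and $Q$. The theorem therefore follows with $c=1/A$ on taking $\varepsilon=\lambda(d\delta)^c$, and it is trivial if this number exceeds $1/2$. Taking $A\ge8$, we may assume $\delta\le2^{-8}$, $\lambda\ge8$ and $d\le2^\lambda$.

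**Step 1. Reduction to finite supports.** Fix $t>0$. In each coordinate, choose finitely many cut points such that each complementary open interval has mass at most $t$ under both $P_i$ and $Q_i$. Collapse each such interval to one of its points. This map is nondecreasing, so it preserves Assumption A1, and it changes the mass of any interval by at most $2t$.

Next replace $(P_i,Q_i)$ by $((1-t)P_i+tQ_i,\ tP_i+(1-t)Q_i)$. This also preserves Assumption A1, because $(a,b)\mapsto(\sqrt a-\sqrt b)^2$ is convex. By (1), letting $t\to0$ reduces (11) to the case where $P_i$ and $Q_i$ have a common finite support.

We may assume that $K$ meets the resulting finite grid. Replace $K$ by a sufficiently small open neighborhood of the convex hull of its grid points. This leaves its grid points unchanged, and makes $K$ bounded, open and convex.

Let $J$ be the integer with $64\delta\le2^{-J}<128\delta$, so that $1\le J+1\le\lambda$. In coordinate $i$, lay the atoms along $[0,1]$ in increasing order, with lengths given by $(P_i+Q_i)/2$, and cut them at the multiples of $2^{-J}$. Each resulting piece is a site. It inherits the location of its atom, and proportional shares $p(s)$ and $q(s)$ of the atom's two masses.

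For a run $I$, the pair $(p(I),q(I))$ is a convex combination of pairs $(P_i(I'),Q_i(I'))$, where the intervals $I'$ are obtained by including or excluding the end atoms of the run. Hence (3) holds.

A *dyadic block of level $j\le J$* is the set of sites in a dyadic subinterval of $[0,1]$ of length $2^{-j}$. For such a block, $p(B)+q(B)=2^{1-j}$ and $|\sqrt{p(B)}-\sqrt{q(B)}|\le2^{-j/2}/8$. It follows that
$$2^{-j-1}\le q(B)\le2^{1-j}.\tag{12}$$

**Step 2. Regions.** Define
$$\Lambda_1=\lceil2^{11}\lambda^4/\varepsilon\rceil,\qquad k=2^{16}\Lambda_1^4,\qquad\Lambda_2=\lceil2^{12}k\lambda^6/\varepsilon\rceil.$$
In each coordinate, start with the list consisting of the single block of level $0$. Given an ordered list of at most $2k$ blocks of level $j$, apply Lemma 4 with $\Lambda=\Lambda_1$ to their diameters, breaking ties by position.

Declare each anchored block $G$ a *region*, and assign it a direction $\sigma_G\in\{+1,-1\}$ in which it is anchored. At most $k$ blocks remain. If $j<J$, their halves form the next list. If $j=J$, declare them *residual cells*. Each coordinate has at most $2k\lambda$ regions.

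We check that each family $\mathcal R_m$, with reaches equal to diameters, satisfies the hypothesis on the intervals (2). If the block in position $v$ belongs to $\mathcal R_m$, then some block in a position $v'\in(v,v+m]$ has at least its diameter. The interval (2) of block $v$ therefore ends no later than the largest location of block $v'$. It is thus disjoint from the intervals of all blocks after position $v'$. Hence no number lies in more than $m+1\le2m$ of these intervals. The mirror statement holds for $\mathcal L_m$.

**Step 3. Cells.** Subdivide each region $G$ as follows, starting from the list $\{G\}$. Write $D=\operatorname{diam}G$. At each level:

- Declare every listed block of diameter at most $D/(4d)$ a *narrow cell*.
- Give every other listed block $B$ the reach $\eta_B=2^{-h}D$ for which $\eta_B/2<\operatorname{diam}B\le\eta_B$, and group these blocks by the integer $h$. There are at most $\lambda+2\le2\lambda$ groups. Declare $B$ a *central cell* if it has at least $2\Lambda_2$ members of its group on each side.
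- At most $8\lambda\Lambda_2$ blocks remain. Halve them to form the next list or, at level $J$, declare them residual cells.

Within a group, no number lies in four of the intervals (2), because the two middle blocks would have total diameter greater than the common reach. The same holds in the mirror direction. Each group therefore satisfies the overlap hypothesis of Lemma 1 with $m=2$, and its central cells are anchored in both directions with $\Lambda=\Lambda_2$.

The cells partition the sites of each coordinate. Their number is at most
$$N:=32k\lambda^3\Lambda_2+k\le(\lambda/\varepsilon)^C.$$
Every block that appears in a list in Step 2 or Step 3 is a union of cells.

**Step 4. The coupling.** Independently in each coordinate, choose a cell $B$ with probability $q(B)$. Then draw a pair of sites $U_i=(S_i',S_i)$ in $B$ as follows.

- In a narrow cell of a region $G$, use Lemma 3(a), oriented so that $\sigma_G\{x(S_i)-x(S_i')\}\ge0$.
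- In a central cell, use Lemma 3(b) with $\eta=\eta_B$.
- In a residual cell, take $S_i'=S_i\sim q/q(B)$.

Set $X_i=x(S_i')$ and $Y_i=x(S_i)$. Then $Y\sim Q$. On a residual cell, $H^2(q,p)\le p(B)+q(B)\le256\delta$. Summing over cells and coordinates shows that the law of $X$ is within $(256\lambda Nd\delta)^{1/2}$ of $P$ in total variation. For large enough $A$, this is at most $\varepsilon/2$. It remains to prove
$$\Pr(X\in K,\ Y\notin K)\le\varepsilon/2.\tag{13}$$

We apply Lemmas 1 and 2 to the states $U_i$, with locations $X_i$. A listed block $B$ is identified with the set of pairs drawn in its cells. This set has probability $q(B)$, and it has the same locations as $B$, because every site has positive probability under $S_i'$. By (12), listed blocks of the same level have probabilities within a factor of four.

**Step 5. Depth along the axes.** Apply Lemma 1 to the families of Step 2, once for each level, scale and direction. There are at most $4\lambda$ applications. Outside an event of probability $256\lambda^4/\Lambda_1\le\varepsilon/8$,
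$$X\in K\text{ and }U_i\text{ in a region }G\quad\Longrightarrow\quad X+\sigma_G(\operatorname{diam}G)\,e_i\in K.\tag{14}$$

Number the regions within each coordinate. Apply Lemma 1 to the groups of Step 3, once for each region number, level, value of $h$ and direction. There are at most $8k\lambda^3$ applications. Outside an event of probability $512k\lambda^6/\Lambda_2\le\varepsilon/8$,
$$X\in K\text{ and }U_i\text{ in a central cell }B\quad\Longrightarrow\quad X\pm\eta_Be_i\in K.\tag{15}$$

**Step 6. Depth against drift and noise.** For a central cell $B$, let $B^-$ and $B^+$ be the third members of its group to its left and to its right. The gap $g^\pm$ between the locations of $B$ and those of $B^\pm$ satisfies $\eta_B<g^\pm\le D<4d\eta_B$. Let $R^\pm\ge1$ be the power of two with $R^\pm\eta_B\le g^\pm<2R^\pm\eta_B$. All distances between locations of $B$ and $B^\pm$ lie in
$$[g^\pm,\ g^\pm+2\eta_B]\subseteq[R^\pm\eta_B,\ 4R^\pm\eta_B].$$

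Number the cells within each coordinate. Sort the central cells of all coordinates into *classes* according to the triple (cell number, $R^-$, $R^+$). There are at most $N_1=4\lambda^2N$ classes, and each contains at most one cell from each coordinate.

When $S_i$ lies in a central cell $B$, write $\eta_i=\eta_B$ and
$$b_i^\pm=\eta_i^{-1}\,\mathsf E\{(Y_i-X_i)_\pm\mid S_i\}.$$
For a given class, set these functions to zero outside the cells of that class. By Lemma 3(b), each of the two resulting collections satisfies the hypothesis of Lemma 2 with $\tau^2=400d\delta$.

Apply Lemma 2 to each class and each sign, with $\theta=\varepsilon/(16N_1)$. The union of the resulting events has probability at most
$$2N_1\cdot C\big(20\sqrt{d\delta}/\theta^2\big)^{1/6}.$$
Both $N_1$ and $1/\theta$ are at most $(\lambda/\varepsilon)^C$, with $C$ independent of $A$. For large enough $A$, the probability is therefore at most $\varepsilon/8$.

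**Step 7. Conclusion.** For each grid point $y\notin K$, fix a vector $v(y)$ such that $\langle v(y),z\rangle<\langle v(y),y\rangle$ for all $z\in K$. This is possible because $K$ is open and convex.

Condition on $(S_1,\dots,S_d)$, with $Y\notin K$. This fixes $v=v(Y)$ and the set $\mathcal C$ of coordinates in central cells, and the $X_i$ remain independent. For $i\in\mathcal C$, the difference $Y_i-X_i$ has conditional mean $\eta_i(b_i^+-b_i^-)$. Since $|Y_i-X_i|\le\eta_i$, its conditional variance is at most $\eta_i^2(b_i^++b_i^-)$. By Chebyshev's inequality, outside an event of probability $\varepsilon/8$,
$$\sum_{i\in\mathcal C}v_i(Y_i-X_i)\le\sum_{i\in\mathcal C}v_i\eta_i(b_i^+-b_i^-)+\Big\{\frac8\varepsilon\sum_{i\in\mathcal C}v_i^2\eta_i^2(b_i^++b_i^-)\Big\}^{1/2}.\tag{16}$$

Suppose that $X\in K$, $Y\notin K$, and none of the four exceptional events of Steps 5–7 occurs. Put $w=v/\langle v,Y-X\rangle$, where the denominator is positive. Then
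$$\langle w,Y-X\rangle=1,\qquad\langle w,z-X\rangle<1\ \text{ for all }z\in K,$$
and (16) holds with $w$ in place of $v$ by homogeneity. We bound the contribution of each type of cell to $\langle w,Y-X\rangle$.

Residual cells contribute zero.

For a coordinate in a narrow cell of a region $G$, (14) gives $w_i\sigma_G\operatorname{diam}G<1$. The difference $Y_i-X_i$ equals $\sigma_G\operatorname{diam}G$ times a number in $[0,1/(4d)]$. Narrow cells therefore contribute at most $1/4$ in total.

For central cells, (15) gives $|w_i|\eta_i<1$. Thus $w$ satisfies conditions 1 and 2 of Lemma 2 in every application made in Step 6. It must therefore violate condition 3 in every one of them. Summing over classes and signs in (16), central cells contribute at most
$$2N_1\theta+(16N_1/\varepsilon)^{1/2}\theta=\frac\varepsilon8+\Big(\frac{\varepsilon}{16N_1}\Big)^{1/2}<\frac12.$$

Hence $\langle w,Y-X\rangle<3/4$, a contradiction. The event in (13) is therefore contained in the union of four events, each of probability at most $\varepsilon/8$. This proves (13), and with it (11). ∎

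### S6 Proofs of Theorems 2 and 3

We use the relative deviation inequalities of Vapnik and Chervonenkis (see Boucheron, Bousquet and Lugosi, 2005, Theorem 5.1). Let $F_n$ be the empirical measure of $n$ independent draws from $F$, and consider a class of sets $I$ that picks out at most $s$ subsets from any $2n$ points. Then each of
$$\sup_I\frac{F(I)-F_n(I)}{\sqrt{F(I)}}\qquad\text{and}\qquad\sup_I\frac{F_n(I)-F(I)}{\sqrt{F_n(I)}}$$
exceeds $t$ with probability at most $4s\exp(-nt^2/4)$. For intervals, we may take $s=(2n+1)^2$.

Since $|\sqrt a-\sqrt b|\le|a-b|/\sqrt{\max(a,b)}$, a union bound over coordinates shows that, with probability at least $1-\gamma$, the pair $(\hat P,P)$ satisfies the inequality of Assumption A1 with
$$\delta=\frac4n\log\frac{8d(2n+1)^2}{\gamma}.$$
If $\delta>1/2$, then (4) is trivial. Otherwise $\lambda\le C\log(2n)$, and Theorem 1 gives (4).

Writing $n=dr$ with $r\ge1$, the right side of (4) is at most
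$$C\log^2(2d/\gamma)\log^2(2r)\,r^{-c}\le C\log^2(2d/\gamma)\,r^{-c/2}.$$
This is at most $\varepsilon$ once $r\ge\{C\log(2d/\gamma)/\varepsilon\}^{4/c}$, which proves Theorem 2.

For Theorem 3, apply Theorem 2 with $d=m$, $P=F^{\otimes m}$, and the same sample in every coordinate. Then $\hat P$ is the conditional law of the resample, and each set $\{T\le t\}$ is Borel and convex. Since $m\le n$, (4) gives the stated bound. Taking $\gamma=n^{-2}$ and any $C_1>1+1/c$, the almost sure statement follows from the Borel–Cantelli lemma. ∎
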